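\documentclass[10pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,stmaryrd,titlesec}
\usepackage[parfill]{parskip}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\matn}{\operatorname{Mat}_N}
\newcommand{\iu}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\bm e}
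\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\titleformat{\section}[block]{\normalfont\filcenter}{\Large\thesection.}{.7em}{\Large\scshape}
\titleformat{\subsection}[runin]{\normalfont}{\large\bfseries\thesubsection.}{.5em}{\large\bfseries}[.]

\title{\scshape Fluctuations in Quantum Unique Ergodicity\\ via Infinitesimal Rotations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the central limit theorem of Benigni, Chen, Lopatto, and Xie for $\langle\bm u,A\bm u\rangle$, where $\bm u$ is an edge eigenvector of a Wigner matrix and $A$ is deterministic and traceless. We show by Taylor expansion that the law of a Wigner matrix is almost invariant under rotations of two coordinates. Summing over all such rotations gives the recursion for the Gaussian moments. The only random matrix results we quote are the isotropic local law for a single resolvent and the boundedness of the spectrum. The argument treats real and complex matrices together. It applies to every eigenvector, and to every $A$ with $\Tr(A^2)/\|A\|^2\to\infty$.
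\end{abstract}

\section{Introduction}

A quantum system satisfies Quantum Unique Ergodicity (QUE) if all of its highly excited eigenstates equidistribute. For Wigner matrices, the basic mean-field model of a chaotic Hamiltonian, equidistribution is understood at three levels of precision.

Let $\bm u$ be a unit eigenvector of an $N\times N$ Wigner matrix, and fix $\varepsilon>0$. The first level is \emph{delocalization}: for a deterministic unit vector $\bm q$, with high probability,
\begin{equation}\label{i:deloc}
|\langle\bm q,\bm u\rangle|^2\le N^{-1+\varepsilon}.
\end{equation}
This follows from the isotropic local law \cite{BEKYY}. The second is \emph{thermalization} \cite{CES21,CESrank,CEH}: for a deterministic self-adjoint $A$ with $\Tr A=0$, with high probability,
\begin{equation}\label{i:eth}
|\langle\bm u,A\bm u\rangle|\le N^{-1+\varepsilon}\sqrt{\Tr(A^2)}.
\end{equation}
The third is a central limit theorem on the scale identified in \eqref{i:eth}. If $A$ is the traceless part of a coordinate projection, it describes the fluctuations of the mass that $\bm u$ puts on those coordinates.

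For eigenvectors at the spectral edge and observables of nearly full rank, this central limit theorem is the main result of Benigni, Chen, Lopatto, and Xie \cite{BCLX}. Its known proofs rest on local laws for products of several resolvents. In this article we deduce both \eqref{i:eth} and the central limit theorem directly from the single-resolvent estimate behind \eqref{i:deloc}.

\subsection{Main Results}
We work with the following ensembles.

\begin{definition}[Wigner matrix]\label{def:wigner}
A Wigner matrix is an $N\times N$ random matrix $H=(h_{ij})$, real symmetric ($\beta=1$) or complex Hermitian ($\beta=2$), whose entries $(h_{ij})_{i\le j}$ are independent and centered. For $i\ne j$ we require $\E|h_{ij}|^2=N^{-1}$, and also $\E h_{ij}^2=0$ if $\beta=2$. On the diagonal, $\E h_{ii}^2=dN^{-1}$ for a constant $d>0$. Finally, for each $p\in\mathbb N$ there is a constant $\mu_p$ such that $\E|\sqrt Nh_{ij}|^p\le\mu_p$ for all $N,i,j$.
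\end{definition}

The case $d=2$ is \cite[Definition 1.1]{BCLX}. The entries need not be identically distributed.

\begin{theorem}[Central Limit Theorem]\label{thm:main}
Let $H$ be a Wigner matrix. Let $A=A_N\neq0$ be deterministic, self-adjoint, and traceless, with real entries if $\beta=1$, and suppose that
\begin{equation}\label{e:rank}
\Tr(A^2)/\|A\|^2\to\infty .
\end{equation}
Let $\ell=\ell_N\in\llbracket1,N\rrbracket$ be deterministic, and let $\bm u$ be a unit eigenvector for the $\ell$-th smallest eigenvalue of $H$. Then
\[
\sqrt{\frac{\beta N^2}{2\Tr(A^2)}}\,\langle\bm u,A\bm u\rangle\to\mathcal N(0,1)
\]
in distribution and in the sense of moments.
\end{theorem}

\begin{remark}
Theorem 1.3 of \cite{BCLX} is the special case in which $A$ is real, $\|A\|\le1$, $\Tr(A^2)\ge N^{1-\delta}$, and $\ell\in\llbracket1,N^{1-\tau}\rrbracket\cup\llbracket N-N^{1-\tau},N\rrbracket$. There $\tau\in(0,1)$ is arbitrary and $\delta=\delta(\tau)$ is small, while here any $\delta\in(0,1)$ is allowed. Theorem \ref{thm:main} also answers two questions from the introduction of \cite{BCLX}, on indices between the edge and the bulk and on observables with $\Tr(A^2)\gg1$.
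\end{remark}

\subsection{Related Works}
Gaussian fluctuations in QUE were first obtained from Dyson Brownian motion and the eigenvector moment flow of \cite{BY}. This was done in \cite{BLque} for projections of rank between $N^\varepsilon$ and $N^{1-\varepsilon}$, and in \cite{CESnormal,CESrank,BC} for general observables in the bulk. A more recent dynamical method \cite{BL26} gives the joint law of finitely many eigenvector projections anywhere in the spectrum.

The proof in \cite{BCLX} is a comparison with the Gaussian ensemble. Following \cite{KY}, it expresses the eigenvector through resolvent integrals and the Helffer--Sj\"ostrand formula, using the level repulsion estimate of \cite{BLdeloc}. The comparison then requires the multi-resolvent local laws of \cite{CESmulti}, a new three-resolvent estimate, and a calculus of graded polynomials for the third-moment terms.

The closest work to ours, and the simplest earlier approach that we know, is that of He, Huang, and Wang \cite[Theorem 1.9]{HHW}. They replace the comparison by a self-consistent equation for the characteristic function. Their theorem gives the joint law for a fixed number of extreme eigenvectors of a real Wigner matrix with identically distributed entries, when $\Tr(A^2)\ge N^\varepsilon\|A\|^2$. The proof keeps the resolvent representation of \cite{KY} and quotes \eqref{i:eth} from \cite{CEH}, where it is derived from a multi-resolvent local law. Direct derivations of microscopic identities also appear in \cite{BH} for eigenvalues and in \cite{HHW2} for random regular graphs.

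We share with \cite{HHW} the plan of finding an equation for the law of the observable. We obtain it from perturbations of $H$ that do not move the eigenvalues, so that the main terms are computed exactly by linear algebra and the errors need only crude bounds. As a result, we use no dynamics, Gaussian comparison, Helffer--Sj\"ostrand calculus, or multi-resolvent local law. The thermalization bound and the weak gap estimate that we need are both proved below.

Several of our ingredients are borrowed. Normal approximation by infinitesimal rotations, for exactly invariant laws, is due to Stein \cite{Stein} and Meckes \cite{Meckes}. Our Taylor expansion is a form of the cumulant expansion of \cite{KKP}. The quantity that defines our cutoff comes from Tao and Vu \cite{TV}, and Lemma \ref{lem:gap} adapts an argument of Nguyen, Tao, and Vu \cite{NTV}. Controlling overlaps by a self-improving bound on a trace with two resolvents is the idea of \cite{CES21}. That third-moment terms gain from parity is also the principle behind the polynomial calculus of \cite{BKYY,BCLX}, although we extract the gain differently.

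\subsection{Proof Strategy}
Normalize $B=A/\sqrt{\Tr(A^2)}$ and set $X=N\langle\bm u,B\bm u\rangle$. For a skew-adjoint matrix $K$, let $L_K$ denote differentiation along the flow $H\mapsto e^{tK}He^{-tK}$. If $H$ is drawn from the GOE or GUE, then $\E L_K\Phi=0$ for every test function $\Phi$. Summing over an orthonormal basis of matrices $K$, one finds
\[
\sum_KL_K^2X=-\beta NX,\qquad\sum_K(L_KX)^2\approx2N .
\]
The choice $\Phi=X^pL_KX$ then gives $\E X^{p+1}\approx(2p/\beta)\,\E X^{p-1}$, the recursion for the Gaussian moments.

For a general Wigner matrix we choose each $K$ to act on two coordinates, so that the flow changes $O(N)$ entries of $H$. We expand $\E L_K\Phi$ in these entries. The first two orders vanish as in the Gaussian case, leaving an error of relative size $N\cdot N^{-3/2}=N^{-1/2}$. There are about $N^2$ matrices $K$, and $L_KX$ is typically of size $N^{-1/2}$. The total error is therefore of order $N$, the same as the main terms. This suffices for an upper bound, and it is how we prove \eqref{i:eth}.

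For the limit law we must gain slightly more. Each third-order term contains three derivatives in a single column $j$. It changes sign when these directions are rotated by the angle $\pi$ in the coordinate plane $(j,j+1)$. By the approximate invariance just established, this rotation hardly changes its expectation, which must therefore be small. This gains another factor of $N^{-1/2}$.

Finally, $X$ is singular where $\lambda_\ell$ meets another eigenvalue, so we multiply $\Phi$ by a cutoff. The cutoff depends only on the spectrum, so $L_K$ annihilates it and the algebra is unchanged.

\subsection{Outline}
Section \ref{s:prelim} fixes notation and states the results we quote. Section \ref{s:reg} introduces the cutoff and bounds the derivatives of our observables. Section \ref{s:main} deduces Theorem \ref{thm:main} from approximate invariance (Lemma \ref{lem:rot}) and thermalization (Lemma \ref{lem:eth}). These lemmas are proved in Sections \ref{s:rot} and \ref{s:eth}.

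\section{Preliminaries}\label{s:prelim}

\subsection{Conventions}
Set $\F=\R$ if $\beta=1$ and $\F=\mathbb C$ if $\beta=2$. Let $\matn$ be the real vector space of self-adjoint $N\times N$ matrices over $\F$. We write $\|M\|$ for the operator norm, $\hs M=(\Tr M^*M)^{1/2}$, and $(\e_a)$ for the standard basis. The eigenvalues of $H$ are $\lambda_1\le\dots\le\lambda_N$, and $\bm u_1,\dots,\bm u_N\in\F^N$ is any measurable choice of orthonormal eigenbasis with $\bm u_\ell=\bm u$. Functions on $\matn$ are evaluated at $H$ unless another argument is indicated.

For nonnegative $\xi$ and $\zeta$, random or not, we write $\xi\prec\zeta$ if for all $\varepsilon,D>0$ we have $\P(\xi>N^\varepsilon\zeta)\le N^{-D}$ for large $N$. We write $O_\prec(\zeta)$ for a quantity whose modulus is $\prec\zeta$. All such bounds are uniform in indices, energies, and deterministic vectors and matrices. They may be multiplied, and summed or maximized over polynomially many terms. If $\xi\prec\zeta$ and $\E\xi^2\le N^C$, then $\E\xi\prec\E\zeta+N^{-D}$ for every $D$. We use these rules without comment.

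\subsection{Notations and Definitions}
We measure matrices by their entries in the eigenbasis of $H$:
\[
|M|_1=\sum_{i,j}|\langle\bm u_i,M\bm u_j\rangle|,\qquad|M|_\infty=\max_{i,j}|\langle\bm u_i,M\bm u_j\rangle|,\qquad\Lambda(M)=N|M|_\infty .
\]
Expanding products in this basis gives
\begin{equation}\label{e:norms}
|M_1M_2M_3|_1\le|M_1|_1|M_2|_\infty|M_3|_1,\qquad|\Tr(M_1M_2)|\le|M_1|_1|M_2|_\infty,\qquad|M|_\infty\le\|M\| .
\end{equation}

\begin{definition}[Local derivatives]
A matrix $W\in\matn$ is \emph{local} if it is supported on $S\times S$ for a set $S$ of at most four indices. A \emph{neighbor} of $H$ is a matrix $H'$ such that $H'-H$ is local and $\|H'-H\|\le N^{-1/3}$. We write $\partial_W$ for the derivative in the direction $W$. The symbol $\partial^m$ stands for any operator $\partial_{W_1}\cdots\partial_{W_m}$ in which each $W_i$ is local and $\|W_i\|\le1$. For a smooth function $\Phi\colon\matn\to\R$, define the random variable
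\[
\tn\Phi_m=\max_{0\le k\le m}\ \sup|\partial^k\Phi(H')|,
\]
where the supremum is over all neighbors $H'$ and all choices of $\partial^k$. We call $\Phi$ \emph{tame} if, for each $m\ge0$, every $\partial^m\Phi$ is bounded by $N^{C_m}$ on all of $\matn$, with $C_m$ independent of $N$.
\end{definition}

\subsection{Local Law}
The following statement is all that we take from random matrix theory.

\begin{theorem}[{\cite[Theorem 2.12]{BEKYY}, \cite[Theorem 7.6]{EKYY}}]\label{thm:input}
Let $H$ be a Wigner matrix, fix $\omega\in(0,1)$, and set $\eta=N^{-1+\omega}$. Uniformly in $|E|\le3$ and deterministic unit vectors $\bm x\in\mathbb C^N$,
\[
|\langle\bm x,(H-E-\iu\eta)^{-1}\bm x\rangle|\prec1 .
\]
Moreover, for every $D>0$ we have $\P(\|H\|>3)\le N^{-D}$ for large $N$.
\end{theorem}

These are weak forms of the isotropic local law and of eigenvalue rigidity. The cited works normalize the variances in each row to sum to one, which we arrange by dividing $H$ by $(1+(d-1)/N)^{1/2}$.

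\begin{corollary}
Uniformly in deterministic unit vectors $\bm x$,
\begin{equation}\label{e:apriori}
\max_i|\langle\bm x,\bm u_i\rangle|^2\prec N^{-1},\qquad\sup_{E\in\R}\sum_i\frac1{|\lambda_i-E|+N^{-1}}\prec N .
\end{equation}
\end{corollary}

\begin{proof}
For $|E|\le3$, the spectral theorem gives
\[
\sum_{i:\,|\lambda_i-E|\le\eta}|\langle\bm x,\bm u_i\rangle|^2\le2\eta\Im\langle\bm x,(H-E-\iu\eta)^{-1}\bm x\rangle\prec\eta .
\]
Take a union bound over $E\in N^{-1}\mathbb Z\cap[-3,3]$. Since $\omega$ is arbitrary, the first claim follows. Summing over $\bm x=\e_1,\dots,\e_N$ shows that the largest number of eigenvalues in an interval of length $N^{-1}$ is $O_\prec(1)$. The second claim follows by summing a harmonic series.
\end{proof}

\section{Regularized Observables}\label{s:reg}

\subsection{Resolvent Bounds}
All of our derivative estimates come from the next lemma. The norm $|\cdot|_1$ always refers to the eigenbasis of $H$, even when it is applied to a function of a neighbor.

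\begin{lemma}\label{lem:res}
Fix $m\ge0$, and let $r\in(0,N^{-1}]$ be deterministic. Then
\[
\sup\big|\partial^m(H'-z)^{-1}\big|_1\prec r^{-1}(Nr)^{-m}.
\]
The supremum is over all neighbors $H'$, all choices of $\partial^m$, and all $z$ with $|\Im z|\le N^{-1}$ at distance at least $r$ from the spectrum of $H'$.
\end{lemma}

\begin{proof}
Write $G(z)=(H-z)^{-1}$, $R(z)=(H'-z)^{-1}$, and $w=\Re z+\iu N^{-1}$. By \eqref{e:apriori}, simultaneously for all $z$ and all local $W$,
\begin{equation}\label{e:local}
|G(w)|_1\prec N,\qquad|W|_\infty\le4\|W\|\max_i\|\bm u_i\|_\infty^2\prec N^{-1}\|W\| .
\end{equation}
The identity $R=G-G(H'-H)R$ and \eqref{e:norms} give $|R(w)|_1\le|G(w)|_1+O_\prec(N^{-1/3})|R(w)|_1$. Hence $|R(w)|_1\prec N$. Next,
\[
R(z)=R(w)+(z-w)R(w)^2+(z-w)^2R(w)R(z)R(w).
\]
Since $|z-w|\le2N^{-1}$ and $\|R(z)\|\le r^{-1}$, \eqref{e:norms} yields $|R(z)|_1\prec r^{-1}$. Finally, $\partial^mR$ is a sum of $m!$ products of the form $\pm RW_1R\cdots W_mR$. By \eqref{e:norms} and \eqref{e:local}, each has norm $|\cdot|_1\prec r^{-m-1}N^{-m}$.
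\end{proof}

\subsection{Eigenvalue Gaps}
We only need to exclude gaps much smaller than $N^{-1}$, even at the edge. This is elementary.

\begin{lemma}\label{lem:gap}
Uniformly in $1\le k<N$ and $t\in[N^{-1/2},1]$, we have $\P(\lambda_{k+1}-\lambda_k\le t/N)\prec t$.
\end{lemma}

\begin{proof}
Let $H^{(a)}$ be the minor obtained by deleting row and column $a$. Let $\nu_a$ be its $k$-th eigenvalue and $\bm v_a$ a corresponding unit eigenvector, chosen as a function of $H^{(a)}$. Let $\bm h_a$ and $\bm u_k'$ be the vectors $H\e_a$ and $\bm u_k$ with entry $a$ deleted, and set $\zeta_a=\sqrt N\langle\bm v_a,\bm h_a\rangle$. Pair the equation $(H^{(a)}-\lambda_k)\bm u_k'=-u_k(a)\bm h_a$ with $\bm v_a$. By interlacing,
\[
N^{-1/2}|u_k(a)||\zeta_a|\le|\nu_a-\lambda_k|\le\lambda_{k+1}-\lambda_k .
\]
Suppose that $\lambda_{k+1}-\lambda_k\le t/N$. Then $|u_k(a)|^2\le1/(4N)$ whenever $|\zeta_a|\ge2t$. The other coordinates carry mass at least $3/4$, so $\|\bm u_k\|_\infty^2\,\#\{a:|\zeta_a|<2t\}\ge3/4$. Markov's inequality and \eqref{e:apriori} give
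\[
\P(\lambda_{k+1}-\lambda_k\le t/N)\prec\max_a\P(|\zeta_a|<2t)+N^{-1}.
\]
Given $H^{(a)}$, the variable $\Re\zeta_a$ is a sum of independent centered terms. Their variances sum to $1/\beta$, and their third absolute moments sum to at most $\mu_3\|\bm v_a\|_\infty$. By the Berry--Esseen theorem, $\P(|\zeta_a|<2t)\le C(t+\E\|\bm v_a\|_\infty)$. Since $H^{(a)}$ is a multiple of a Wigner matrix, \eqref{e:apriori} gives $\E\|\bm v_a\|_\infty\prec N^{-1/2}\le t$.
\end{proof}

\subsection{The Cutoff}
For $M\in\matn$, set
\[
X_M=N\langle\bm u_\ell,M\bm u_\ell\rangle=N\Tr(PM),\qquad P=\bm u_\ell\bm u_\ell^* .
\]
We view $\lambda_\ell$, $P$, and $X_M$ as smooth functions on the open subset of $\matn$ where the $\ell$-th eigenvalue is simple.

\begin{definition}[Cutoff]
Set $\kappa=1/13$ and $\gamma=N^{-1-\kappa}$. Fix a smooth function $\theta\colon[0,\infty)\to[0,1]$ that equals $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. Define
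\[
Q=\gamma^2\sum_{k\ne\ell}(\lambda_k-\lambda_\ell)^{-2},\qquad\chi=\theta(Q).
\]
Where $\lambda_\ell$ is not simple, $\chi$ and all products containing it are defined to be zero.
\end{definition}

\begin{lemma}\label{lem:cut}
We have $\P(\chi\ne1)\prec N^{-\kappa/2}$. Further, fix $n$ and $m$, and let $M_1,\dots,M_n\in\matn$ be deterministic with $\|M_s\|\le N$. Then $\Phi=\chi X_{M_1}\cdots X_{M_n}$ is tame, and
\begin{equation}\label{e:cut}
\tn\Phi_m\prec N^{m\kappa}\Lambda(M_1)\cdots\Lambda(M_n).
\end{equation}
\end{lemma}

\begin{proof}
Take $t=N^{-\kappa/2}$. By Lemma \ref{lem:gap}, outside an event of probability $O_\prec(t)$ we have $|\lambda_k-\lambda_\ell|\ge t/N$ for all $k\ne\ell$. In that case, by \eqref{e:apriori},
\[
\sqrt Q\le\sum_{k\ne\ell}\frac{\gamma}{|\lambda_k-\lambda_\ell|}\le\frac{2\gamma}t\sum_k\frac1{|\lambda_k-\lambda_\ell|+N^{-1}}\prec N^{-\kappa/2}.
\]
This proves the first claim.

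Let $\mathcal G$ be the closed set of matrices whose $\ell$-th eigenvalue is at distance at least $\gamma$ from the others. The function $\Phi$ is smooth near $\mathcal G$ and vanishes outside it. It is therefore smooth everywhere, and we need only bound its derivatives at neighbors $H'\in\mathcal G$. Let $\mathcal C$ be the circle of radius $\gamma/2$ about $\lambda_\ell(H')$. For matrices close to $H'$, with resolvent $R(z)$, the residue theorem and first-order perturbation theory give
\[
P=-\frac1{2\pi\iu}\oint_{\mathcal C}R(z)\,\dd z,\qquad\partial_W\lambda_\ell=\Tr(PW),\qquad Q=\frac{\gamma^2}{2\pi\iu}\oint_{\mathcal C}\frac{\Tr R(z)}{(z-\lambda_\ell)^2}\,\dd z .
\]
We differentiate these formulas at $H'$, keeping $\mathcal C$ fixed. Lemma \ref{lem:res} with $r=\gamma/2$ gives $|\partial^kR(z)|_1\prec\gamma^{-1}N^{k\kappa}$ on $\mathcal C$. Using \eqref{e:norms} and \eqref{e:local}, we obtain in turn, for each fixed $k\ge0$,
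\[
|\partial^kP|_1\prec N^{k\kappa},\qquad|\partial^{k+1}\lambda_\ell|\prec N^{k\kappa-1}=\gamma N^{(k+1)\kappa},\qquad|\partial^kQ|\prec N^{k\kappa}.
\]
Hence $|\partial^k\chi|\prec N^{k\kappa}$ and $|\partial^kX_M|\prec N^{k\kappa}\Lambda(M)$. These bounds hold simultaneously for all neighbors in $\mathcal G$ and all directions, so the product rule gives \eqref{e:cut}. Tameness follows from the same formulas at an arbitrary point of $\mathcal G$, using the deterministic bound $\|\partial^kR(z)\|\le k!\,(2/\gamma)^{k+1}$ on $\mathcal C$.
\end{proof}

\section{Rotations and Proof of the Main Theorem}\label{s:main}

\subsection{Preliminary Lemmas}
For a skew-adjoint matrix $K$ over $\F$ and $M\in\matn$, define
\[
L_K\Phi(H)=\frac{\dd}{\dd t}\Big|_{t=0}\Phi(e^{tK}He^{-tK})=\partial_{[K,H]}\Phi(H),\qquad M_K=[M,K].
\]
The matrix $M_K$ is self-adjoint and traceless. Conjugating $H$ preserves its spectrum and conjugates $P$, so
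\begin{equation}\label{e:LX}
L_K\chi=0,\qquad L_KX_M=X_{M_K}.
\end{equation}

Let $\mathcal K$ consist of the matrices $(\e_a\e_b^*-\e_b\e_a^*)/\sqrt2$ with $a<b$. If $\beta=2$, include also $\iu(\e_a\e_b^*+\e_b\e_a^*)/\sqrt2$ for $a<b$ and $\iu\e_a\e_a^*$ for all $a$. This is an orthonormal basis of the skew-adjoint matrices for the inner product $\Tr(K^*K')$, and $|\mathcal K|\le N^2$. Sums over $K$ run over $\mathcal K$. Multiplying out gives
\[
\sum_KKMK=\frac{2-\beta}2M-\frac\beta2(\Tr M)I,\qquad M\in\matn .
\]
Call $B\in\matn$ \emph{normalized} if it is deterministic, $\Tr B=0$, and $\hs B=1$. For such $B$,
\begin{equation}\label{e:casimir}
\sum_K(B_K)_K=-\beta NB,\qquad\sum_K\hs{B_K}^2=\beta N,\qquad\sum_K\hs{B_K}\le2N^{3/2}.
\end{equation}
The first identity follows from $(B_K)_K=BK^2-2KBK+K^2B$ and the previous display with $M=I$ and $M=B$. The second follows from $\hs{B_K}^2=-\Tr(B(B_K)_K)$, and the last bound from the Cauchy--Schwarz inequality.

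We also use the generators $J_j=\e_j\e_{j+1}^*-\e_{j+1}\e_j^*$ for $1\le j\le N$, with indices taken modulo $N$. For $M\in\matn$ we have $\hs{M_{J_j}}^2\le4\hs{MJ_j}^2=4\|M\e_j\|^2+4\|M\e_{j+1}\|^2$, and so
\begin{equation}\label{e:J}
\sum_j\hs{M_{J_j}}\le\sqrt{8N}\,\hs M .
\end{equation}

\begin{lemma}[Approximate rotation invariance]\label{lem:rot}
Let $\Phi$ be tame. Let $K$ be a skew-adjoint matrix over $\F$ with $\|K\|\le1$, supported on $S\times S$ for a set $S$ of two indices. For every $D>0$,
\begin{align}
|\E L_K\Phi|&\prec N^{-1/2}\,\E\tn\Phi_3+N^{-D},\label{e:rot1}\\
|\E L_K\Phi|&\prec N^{-1}\,\E\tn\Phi_6+N^{-3/2}\sum_j\E\tn{L_{J_j}\Phi}_3+N^{-D}.\label{e:rot2}
\end{align}
The bounds are uniform in $K$ and in functions $\Phi$ with the same tameness constants.
\end{lemma}

\begin{lemma}[Eigenvector thermalization]\label{lem:eth}
Uniformly in deterministic traceless $M\in\matn$, we have $\Lambda(M)\prec\hs M$.
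\end{lemma}

The estimate in Lemma \ref{lem:eth} is due to Cipolloni, Erd\H{o}s, and Henheik \cite[Theorem 2.2]{CEH}. In Section \ref{s:eth} we derive it independently from \eqref{e:rot1}.

\subsection{The Moment Recursion}
We now carry out the computation sketched in the introduction.

\begin{proposition}\label{prop:rec}
Fix an integer $p\ge0$. Uniformly in $\ell$ and in normalized $B$,
\begin{equation}\label{e:rec}
\E X_B^{p+1}=\frac{2p}\beta\,\E\big[X_{B^2}X_B^{p-1}\big]+O_\prec(N^{-1/26}).
\end{equation}
Here and below, terms with a factor $p$ are absent when $p=0$.
\end{proposition}

\begin{proof}
For $K\in\mathcal K$, set $\Phi_K=\chi X_B^pX_{B_K}$. By \eqref{e:LX}, for any skew-adjoint $J$,
\begin{equation}\label{e:LPhi}
L_J\Phi_K=\chi\big(X_B^pX_{(B_K)_J}+pX_B^{p-1}X_{B_J}X_{B_K}\big).
\end{equation}
We have $X_{B_K}=N\Tr([P,B]K)$, and $[P,B]$ is skew-adjoint. Parseval's identity therefore gives
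\[
\sum_KX_{B_K}^2=N^2\hs{[P,B]}^2=2NX_{B^2}-2X_B^2 .
\]
Take $J=K$ in \eqref{e:LPhi}, sum over $K$, and use \eqref{e:casimir}. This yields the exact identity
\begin{equation}\label{e:exact}
\frac1{\beta N}\sum_KL_K\Phi_K=\chi\Big(-X_B^{p+1}+\frac{2p}\beta X_{B^2}X_B^{p-1}-\frac{2p}{\beta N}X_B^{p+1}\Big).
\end{equation}

We next bound the expectation of the left side. Commutators are traceless, so Lemmas \ref{lem:cut} and \ref{lem:eth} give $\tn{\Phi_K}_6\prec N^{6\kappa}\hs{B_K}$. Together with \eqref{e:LPhi} and \eqref{e:J}, they also give
\[
\sum_j\tn{L_{J_j}\Phi_K}_3\prec N^{3\kappa}\sum_j\Big(\hs{(B_K)_{J_j}}+\hs{B_{J_j}}\hs{B_K}\Big)\prec N^{1/2+3\kappa}\hs{B_K}.
\]
By \eqref{e:rot2}, $|\E L_K\Phi_K|\prec N^{-1+6\kappa}\hs{B_K}+N^{-D}$. By \eqref{e:casimir}, the expectation of \eqref{e:exact} is then $O_\prec(N^{-1/2+6\kappa})$.

It remains to simplify the right side. The matrix $M=B^2-N^{-1}I$ is traceless, and
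\begin{equation}\label{e:square}
X_{B^2}=1+X_M,\qquad\hs M\le\hs{B^2}\le\|B\|\le1 .
\end{equation}
Thus $|X_B|+|X_{B^2}|\prec1$ by Lemma \ref{lem:eth}. The last term of \eqref{e:exact} contributes $O_\prec(N^{-1})$. By Lemma \ref{lem:cut}, replacing $\chi$ by $1$ changes the expectation by $O_\prec(N^{-\kappa/2})$. Since $1/2-6\kappa=\kappa/2=1/26$, this proves \eqref{e:rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $m_q$ be the supremum of $\|X_B\|_{L^q}$ over normalized $B$. By \eqref{e:square},
\begin{equation}\label{e:var}
\|X_{B^2}-1\|_{L^q}\le m_q\|B\| .
\end{equation}
We first show that each $m_q$ is bounded in $N$. Take $p=2q-1$ in \eqref{e:rec} and apply H\"older's inequality. For large $N$,
\[
\|X_B\|_{L^{2q}}^{2q}\le4q\|X_{B^2}\|_{L^q}\|X_B\|_{L^{2q}}^{2q-2}+1,\qquad\text{hence}\qquad\|X_B\|_{L^{2q}}^2\le4q\|X_{B^2}\|_{L^q}+1 .
\]
The case $p=0$ of \eqref{e:rec} shows that the matrix $M$ in \eqref{e:square} satisfies $\E X_M=o(1)$. Since $X_{B^2}\ge0$, it follows that $\|X_{B^2}\|_{L^1}\le2$, so $m_2\le3$. By \eqref{e:var} we also have $m_{2q}^2\le4q(1+m_q)+1$. Induction along powers of two now bounds every $m_q$.

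Take $B=A/\hs A$, so that $\|B\|\to0$ by \eqref{e:rank}. By \eqref{e:rec}, \eqref{e:var}, and the Cauchy--Schwarz inequality,
\[
\E X_B=o(1),\qquad\E X_B^{p+1}=\frac{2p}\beta\,\E X_B^{p-1}+o(1)\quad\text{for each }p\ge1 .
\]
Hence all moments of $\sqrt{\beta/2}\,X_B$ converge to those of $\mathcal N(0,1)$. The Gaussian law is determined by its moments, so convergence in distribution follows.
\end{proof}

\section{Proof of Lemma \ref{lem:rot}}\label{s:rot}

We omit additive errors of size $N^{-D}$ from the notation.

\emph{Step 1: Taylor expansion.} For $j\notin S$, let $\mathcal V_j$ be the space of matrices $\bm x\e_j^*+\e_j\bm x^*$ with $\bm x\in\F^N$ supported on $S$. Let $\mathcal V_0\subset\matn$ be the space of matrices supported on $S\times S$. The map $[K,\cdot]$ preserves each of these spaces, and it is antisymmetric for the inner product $\Tr(VV')$. Let $\xi_j$ be the component of $H$ in $\mathcal V_j$. The remaining part of $H$ is supported on $S^c\times S^c$ and commutes with $K$. Therefore
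\begin{equation}\label{e:split}
L_K\Phi(H)=\partial_{[K,\xi_0]}\Phi(H)+\sum_{j\notin S}\partial_{[K,\xi_j]}\Phi(H).
\end{equation}

Fix one of these components and call it $\xi$. It is local, centered, and independent of $H-\xi$, and $\|\xi\|\prec N^{-1/2}$. Taylor's formula, with the directions $\xi$ and $[K,\xi]$ held fixed, reads
\[
\partial_{[K,\xi]}\Phi(H)=\sum_{m=1}^{n-1}T_m+\mathcal R_n,\qquad T_m=\frac1{(m-1)!}\big(\partial_\xi^{m-1}\partial_{[K,\xi]}\Phi\big)(H-\xi).
\]
If $\|\xi\|\le N^{-1/3}$, the segment from $H-\xi$ to $H$ consists of neighbors, so $|\mathcal R_n|\le2\|\xi\|^n\tn\Phi_n$. By tameness, $|\mathcal R_n|\le N^C\|\xi\|^n$ always. Thus
\begin{equation}\label{e:rem}
\E|\mathcal R_n|\prec N^{-n/2}\,\E\tn\Phi_n .
\end{equation}

\emph{Step 2: The first two orders vanish.} By independence, $\E T_1=0$. Taking $n=2$, we see that $\xi_0$ contributes $O_\prec(N^{-1}\E\tn\Phi_2)$ to the expectation of \eqref{e:split}.

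Now let $\xi=\xi_j$ with $j\notin S$, and fix an orthonormal basis $\mathcal B$ of the real vector space $\mathcal V_j$, which has dimension $2\beta$. By Definition \ref{def:wigner}, the covariance of $\xi$ is a multiple of the identity on $\mathcal V_j$. Hence $\E T_2$ is a multiple of
\[
\E\sum_{V\in\mathcal B}\big(\partial_V\partial_{[K,V]}\Phi\big)(H-\xi).
\]
The sum is the trace of the product of a symmetric operator, the Hessian of $\Phi$ on $\mathcal V_j$, with the antisymmetric operator $[K,\cdot]$. So $\E T_2=0$. Taking $n=3$ in \eqref{e:rem} and summing over $j$ proves \eqref{e:rot1}.

\emph{Step 3: The third order is odd.} For \eqref{e:rot2} we take $n=4$. The remainders sum to $O_\prec(N^{-1}\E\tn\Phi_4)$, and it remains to bound $\E T_3$. Expand $\xi$ and $[K,\xi]$ in the basis $\mathcal B$ and use independence. Then replace the argument $H-\xi$ by $H$, estimating the difference as in \eqref{e:rem}. This gives
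\begin{equation}\label{e:T3}
|\E T_3|\prec N^{-3/2}\max_{V_1,V_2,V_3\in\mathcal B}\big|\E\,\partial_{V_1}\partial_{V_2}\partial_{V_3}\Phi\big|+N^{-2}\,\E\tn\Phi_4 .
\end{equation}
At most two indices $j$ have $j+1\in S$. For these we bound the maximum by $\E\tn\Phi_3$. For any other $j\notin S$, write $J=J_j$ and set
\[
V_i(t)=e^{tJ}V_ie^{-tJ},\qquad\mathcal D_t=\partial_{V_1(t)}\partial_{V_2(t)}\partial_{V_3(t)} .
\]
Each $V_i(t)$ has norm at most one and involves only the indices in $S\cup\{j,j+1\}$, so it is local. The matrix $e^{\pi J}$ sends $\e_j$ to $-\e_j$ and fixes the vectors supported on $S$. Hence $V_i(\pi)=-V_i$ and $\mathcal D_\pi=-\mathcal D_0$.

The product rule gives $\partial_VL_J-L_J\partial_V=\partial_{[J,V]}$. Since $V_i'(t)=[J,V_i(t)]$, it follows that
\[
\frac{\dd}{\dd t}\mathcal D_t\Phi=\mathcal D_tL_J\Phi-L_J\mathcal D_t\Phi .
\]
Integrate over $t\in[0,\pi]$ and take expectations. The first term on the right is bounded by $\tn{L_J\Phi}_3$. To the second we apply \eqref{e:rot1}, noting that $\mathcal D_t\Phi$ is tame and $\tn{\mathcal D_t\Phi}_3\le\tn\Phi_6$. We obtain
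\[
2|\E\,\mathcal D_0\Phi|=|\E\,\mathcal D_\pi\Phi-\E\,\mathcal D_0\Phi|\prec\E\tn{L_J\Phi}_3+N^{-1/2}\,\E\tn\Phi_6 .
\]
Inserting this into \eqref{e:T3} and summing over $j$ proves \eqref{e:rot2}. \qed

\section{Proof of Lemma \ref{lem:eth}}\label{s:eth}

By homogeneity it suffices to consider a normalized matrix $B$. We show that, for deterministic $\Gamma\in[1,N]$,
\begin{equation}\label{e:improve}
\Lambda(B)\prec\Gamma\qquad\Longrightarrow\qquad\Lambda(B)\prec\Gamma^{7/8}.
\end{equation}
Starting from the trivial bound $\Lambda(B)\le N$, this gives $\Lambda(B)\prec N^{(7/8)^n}$ for every fixed $n$, which is the lemma.

Assume that $\Lambda(B)\prec\Gamma$, and write $b_K=\hs{B_K}$ for $K\in\mathcal K$. The matrix $B_K$ has rank at most four. Applying \eqref{e:apriori} to its eigenvectors gives $\Lambda(B_K)\prec b_K$.

Fix $E,E'\in\R$. Define
\[
\rho_E=\frac1{1+N^2(H-E)^2}=\frac1{2\iu N}\Big((H-E-\iu N^{-1})^{-1}-(H-E+\iu N^{-1})^{-1}\Big)
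\]
and the symmetric bilinear form $F(M,M')=N^2\Re\Tr(\rho_EM\rho_{E'}M')$ on $\matn$. For $M$ and $M'$ of bounded norm, this is a tame function of $H$. Lemma \ref{lem:res} with $r=N^{-1}$ gives $|\partial^m\rho_E|_1\prec1$ at all neighbors. By \eqref{e:norms},
\begin{equation}\label{e:F}
\tn{F(M,M')}_3\prec\Lambda(M)\Lambda(M').
\end{equation}
As in \eqref{e:LX}, we have $L_KF(M,M')=F(M_K,M')+F(M,M'_K)$. Set
\[
Y=F(B,B)=\sum_{i,j}\frac{N^2|\langle\bm u_i,B\bm u_j\rangle|^2}{\big(1+N^2(\lambda_i-E)^2\big)\big(1+N^2(\lambda_j-E')^2\big)}\ge0,\qquad Z=Y+\Gamma^{7/4}.
\]

Fix an integer $p\ge4$, and let $\Phi_K=Y^{p-1}F(B,B_K)$. By \eqref{e:casimir} and \eqref{e:F},
\begin{align}
\sum_KL_K\Phi_K&=-\beta NY^p+Y^{p-1}\sum_KF(B_K,B_K)+2(p-1)Y^{p-2}\sum_KF(B,B_K)^2\notag\\
&=-\beta NY^p+O_\prec\big(NZ^{p-1}+N\Gamma^2Z^{p-2}\big)\notag\\
&=-\beta NY^p+O_\prec\big(N\Gamma^{7/4}Z^{p-1}\big).\label{e:ethsum}
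\end{align}

We next bound $\tn{\Phi_K}_3$. At any neighbor $H'$, the mean value theorem, \eqref{e:F}, and $\Gamma\le N$ give
\[
0\le Y(H')\le Y+N^{-1/3}\tn Y_1\prec Y+\Gamma^{5/3}\le Z .
\]
Each term in a derivative of $\Phi_K$ of order at most three has $m\le3$ differentiated factors $Y$. These are $O_\prec(\Gamma^2)$, the other factors $Y$ are $O_\prec(Z)$, and the factor coming from $F(B,B_K)$ is $O_\prec(\Gamma b_K)$. Since $\Gamma^2/Z\le\Gamma^{1/4}$,
\[
\tn{\Phi_K}_3\prec\Gamma b_K\sum_{m=0}^3\Gamma^{2m}Z^{p-1-m}\le4b_K\Gamma^{7/4}Z^{p-1}.
\]
By \eqref{e:rot1} and \eqref{e:casimir}, it follows that $\sum_K|\E L_K\Phi_K|\prec N\Gamma^{7/4}\E Z^{p-1}$. Taking expectations in \eqref{e:ethsum}, we find $\E Y^p\prec\Gamma^{7/4}\E Z^{p-1}$. Therefore
\[
\E Z^p\le2^p\big(\E Y^p+\Gamma^{7p/4}\big)\prec\Gamma^{7/4}\,\E Z^{p-1}\le\Gamma^{7/4}(\E Z^p)^{1-1/p},
\]
so $\E Z^p\prec\Gamma^{7p/4}$. Since $p$ is arbitrary, Markov's inequality gives $Y\prec\Gamma^{7/4}$, uniformly in $E$ and $E'$.

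Finally, take a union bound over $E,E'\in N^{-1}\mathbb Z\cap[-3,3]$. When $\|H\|\le3$, for any $i$ and $j$ there are such points $E$ and $E'$ within $N^{-1}$ of $\lambda_i$ and $\lambda_j$, respectively. For this choice, $N^2|\langle\bm u_i,B\bm u_j\rangle|^2\le4Y$. Hence $\Lambda(B)^2\prec\Gamma^{7/4}$, which is \eqref{e:improve}. \qed

\end{document}
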